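# Wheel conditions and defining relations for all quantum loop groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neguț and Tsymbaliuk proved that the positive half of a quantum loop group of finite type is isomorphic to the shuffle algebra cut out by the Feigin–Odesskii wheel conditions. We prove such an isomorphism for every symmetrizable Kac–Moody algebra, and more generally for every quiver with arbitrary parameters in characteristic zero, including roots of unity. Both the conditions and the relations are indexed by strongly connected digraphs with odd first Betti number $2k+1$. Each contributes differential conditions of order exactly $k$, and their number is a toric $g$-number. Up to subdivision, every digraph with nonzero $g$-number is needed for some Kac–Moody algebra. We also determine exactly which Cartan matrices require only the previously known kinds of conditions.

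## 1. Introduction

### 1.1. The problem

Let $\mathbb K$ be a field of characteristic $0$. Let $Q$ be a finite quiver with vertex set $I$, whose elements we call *colours*. Each arrow $a$ carries a parameter $q_a\in\mathbb K^\times$. Put
$$\zeta_{ij}(z,z')=c_{ij}(z,z')\,(z-z')^{-\delta_{ij}}\prod_{a:i\to j}\Big(1-\frac{z'}{q_az}\Big),$$
where $c_{ij}$ is any nonzero scalar multiple of a Laurent monomial. Let $\widetilde U$ be generated by the coefficients of $\mathsf e_i(z)=\sum_{d\in\mathbb Z}\mathsf e_{i,d}z^{-d}$, subject to
$$(z-z')^{\delta_{ij}}\zeta_{ji}(z',z)\,\mathsf e_i(z)\mathsf e_j(z')=(z-z')^{\delta_{ij}}\zeta_{ij}(z,z')\,\mathsf e_j(z')\mathsf e_i(z).\tag{1}$$

For $\mathbf n\in\mathbb N^I$, let $N$ be a set with $n_i$ elements of colour $i$. Put $\mathcal O=\mathbb K[z_v^{\pm1}:v\in N]$ and $\mathfrak S=\prod_iS_{n_i}$. Write $\mathrm{Sym}$ and $\mathrm{Alt}$ for the sum and the signed sum over $\mathfrak S$. Let $\Delta\in\mathcal O$ be the product of the Vandermonde determinants of the colours. We omit colour indices when the variables determine them.

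The big shuffle algebra is $\mathcal V=\bigoplus_{\mathbf n}\mathcal V_{\mathbf n}$, where $\mathcal V_{\mathbf n}=\mathcal O^{\mathfrak S}$, with product
$$R*R'=\frac1{\mathbf n!\,\mathbf n'!}\,\mathrm{Sym}\Big[RR'\prod_{v\in N,\,w\in N'}\zeta(z_v,z_w)\Big].$$
There is a homomorphism $\Upsilon:\widetilde U\to\mathcal V$ sending $\mathsf e_{i,d}$ to $z^d$, with $z$ of colour $i$ [E, FO]. The problem is to describe its kernel and its image $\mathcal S$.

The **Kac–Moody case** is the following. Let $a_{ij}=2d_{ij}/d_{ii}$ be a generalized Cartan matrix, with $(d_{ij})$ a symmetric integer matrix and $d_{ii}>0$. Take one arrow $i\to j$, with parameter $q^{d_{ij}}$, whenever $d_{ij}\ne0$. Normalize by
$$\zeta_{ii}=\frac{z-q^{-d_{ii}}z'}{z-z'},\qquad \zeta_{ij}=\pm(z-q^{-d_{ij}}z')\ \text{ if }d_{ij}<0,\qquad \zeta_{ij}=1\ \text{ if }d_{ij}=0,$$
with opposite signs for $(i,j)$ and $(j,i)$. This is the setting of [NT1], with rational functions replaced by their numerators.

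### 1.2. Previous results

The Kac–Moody case was solved for three classes of matrices, with $q$ generic.

* **Finite type** (Neguț–Tsymbaliuk [NT1]). The Drinfeld–Serre relations generate $\ker\Upsilon$, and the Feigin–Odesskii wheel conditions cut out $\mathcal S$.
* **Strongly symmetrizable matrices**, meaning $d_{ij}\in\{0,-\frac12\max(d_{ii},d_{jj})\}$ for $i\neq j$ (Neguț [N3]). The answer is the same.
* **Symmetric matrices** (Neguț [N1]). Further two-colour "zig-zag" conditions and relations are needed.

Other quivers have been treated case by case. These include the quivers of preprojective Hall algebras [NSS], toric Calabi–Yau threefolds [N4], twisted types [NW], and orthosymplectic superalgebras [NT2]. The last paper finds a "scary wheel", a vanishing condition of order two in seven variables, and asks for a general framework explaining it.

For arbitrary $Q$, Neguț [N2] proved that $\mathcal S$ is cut out by some recursively computable ideals supported on wheels, with dual relations. He did not describe these ideals. To my knowledge the problem was open even in rank two, for $(a_{12},a_{21})=(-2,-3)$ or $(-2,-4)$.

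### 1.3. Essential digraphs

Digraphs are finite and loopless, and may have multiple edges. Subgraphs need not be induced. A digraph is *strong* if it is strongly connected and has an edge. A *feedback set* is a set of edges meeting every directed cycle.

For $G=(V,E)$, let $M_G\subset\mathbb K[y_e:e\in E]$ be the ideal generated by the monomials $y^A=\prod_{e\in A}y_e$, with $A$ a feedback set. Equivalently,
$$M_G=\bigcap_{C\text{ directed cycle}}(y_e:e\in C).$$
We write $\mathsf M_G$ for the same ideal in variables $Y_e$.

Let $G$ be strong, and let $Z\subset\mathbb R^E$ be its space of circulations. It has dimension $b(G)=|E|-|V|+1$. Let $\sigma_G\subset Z^*$ be the cone dual to the cone of nonnegative circulations. Stanley's toric $g$-polynomial [St] of a pointed cone $\tau$ equals $1$ for $\tau=\{0\}$. Otherwise it is determined by
$$\deg g_\tau<\tfrac12\dim\tau,\qquad t^{\dim\tau}g_\tau(1/t)=\sum_{\eta\text{ face of }\tau}g_\eta(t)(t-1)^{\dim\tau-\dim\eta}.$$

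**Definition.** If $b(G)=2k+1$, let $g(G)$ be the coefficient of $t^k$ in $g_{\sigma_G}(t)$. If $g(G)\ne0$, call $G$ *essential of order $k$*. In that case define two finite-dimensional spaces.

* $\mathcal D_G$ consists of the forms $D(\xi_v:v\in V)$ of degree $k$ that are killed by $\prod_{(v\to w)\in A}(\partial_{\xi_v}-\partial_{\xi_w})$ for every feedback set $A$.
* $\mathcal F_G$ consists of the forms $F\in M_G$ of degree $k+1$ that vanish under $y_{v\to w}=x_v-x_w$.

A *lift* of $F\in\mathcal F_G$ is an element $\widetilde F\in\mathsf M_G$ that vanishes under $Y_{v\to w}=1-u_w/u_v$ and satisfies
$$\widetilde F(1-\exp(-y))=F(y)+\text{terms of higher degree}.$$
Lemma 3.1 gives a closed formula for a lift. Any lift may be used below.

**Examples.**

1. The essential digraphs of order $0$ are the directed cycles. Here one can take $D=1$, $F=\sum y_e$ and $\widetilde F=1-\prod(1-Y_e)$.
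2. Two vertices joined by $k+1$ edges in each direction form an essential digraph of order $k$, with $g=1$. The scary wheel of [NT2] is a subdivision of the case $k=1$. Subdivision does not change $\sigma_G$.
3. For a directed $2k$-cycle with every edge doubled, $\sigma_G$ is the cone over a cross-polytope. Thus $g(G)$ is the Catalan number $\binom{2k}k-\binom{2k}{k-1}$.

### 1.4. Results

Let $\Gamma_N$ be the digraph on $N$ with one edge $e:v\to w$ for each $v\ne w$ and each arrow $a$ from the colour of $v$ to the colour of $w$. Put $\ell_e=1-z_w/(q_az_v)$.

A **wheel** is an essential subgraph $G\subset\Gamma_N$ for which the locus $T_G=\{\ell_e=0:e\in E(G)\}$ is nonempty. This locus has the form $z_v=p_vu$ for $v\in V(G)$, where $p_v\in\mathbb K^\times$ are constants and $u$ and the other variables are free. The **wheel conditions** of $G$ on $R\in\mathcal V_{\mathbf n}$ are
$$D\big(z_v\partial_{z_v}\big)(\Delta R)\,\big|_{T_G}=0\qquad(D\in\mathcal D_G).\tag{W}$$

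For a monomial $Y^m\in\mathsf M_{\Gamma_N}$, call a total order $v_1\prec\dots\prec v_n$ on $N$ *admissible* if $m_e>0$ for every edge $e:v\to w$ with $v\prec w$. Such orders exist. Set
$$\Xi_N(Y^m)=\frac{\ell^m}{\Delta\prod_{v\prec w}\zeta(z_v,z_w)}\;\mathsf e(z_{v_1})\cdots\mathsf e(z_{v_n}),\tag{2}$$
and extend linearly. The prefactor is a Laurent polynomial, and §3.2 shows that the choice of order does not matter. Put $A_G=E(\Gamma_{V(G)})\setminus E(G)$. The **wheel relations** of $G$ are the coefficients of
$$\Xi_{V(G)}\big(Y^{A_G}\widetilde F\big)=0\qquad(F\in\mathcal F_G).\tag{R}$$

**Theorem A.** *For every quiver and all parameters, $\Upsilon$ induces an isomorphism*
$$\widetilde U\big/\big(\text{relations (R) of all wheels}\big)\ \xrightarrow{\ \sim\ }\ \{R\in\mathcal V:\ R\text{ satisfies (W) for all wheels}\}.$$
*For each $G$ it suffices to use $g(G)$ elements of $\mathcal D_G$ and $g(G)$ elements of $\mathcal F_G$, which depend only on the abstract digraph $G$.*

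The spaces $\mathcal D_G$ and $\mathcal F_G$ are given by finite linear systems over $\mathbb Q$; I do not give closed-form bases. For a particular quiver, some wheels may be redundant. As a uniform statement, however, Theorem A is sharp already for Kac–Moody algebras.

**Theorem B.** *Let $G$ be essential and let $q$ not be a root of unity. There is a symmetrizable Cartan matrix, with off-diagonal entries in $\{0,-2,-3\}$, and a wheel $G'$ that is a subdivision of $G$, with the following properties.*

1. *The $g(G)$ conditions of $G'$ are linearly independent on the space cut out by all wheels not $\mathfrak S$-conjugate to $G'$.*
2. *The relations of $G'$ do not follow from (1) and the relations of those other wheels.*

In particular, quantum loop groups of Kac–Moody type need relations involving arbitrarily many colours. In all the Kac–Moody cases of §1.2, two colours suffice.

Finally, we find the exact range of the classical descriptions. For $d_{ij}<0$, let $s,t\subset\mathbb Z$ be finite arithmetic progressions with steps $d_{ii}$ and $d_{jj}$. Put
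$$n(s,t)=|(s+d_{ij})\cap t|,\qquad m(s,t)=\min\big(n(s,t),n(t,s)\big).$$
Specialize variables of colour $i$ to $uq^h$ $(h\in s)$ and variables of colour $j$ to $u'q^h$ $(h\in t)$. The **two-string condition** says that $R$ then becomes divisible by $(u-u')^{m(s,t)}$. These conditions include the zig-zag conditions of [N1]. The Feigin–Odesskii conditions are the case $t=\{0\}$, $s=\{d_{ij},d_{ij}+d_{ii},\dots,-d_{ij}\}$.

**Theorem C.** *Consider the Kac–Moody case, with $q$ not a root of unity.*

1. *The two-string conditions cut out $\mathcal S$ if and only if, whenever $a_{ij}<0$, one of $a_{ij},a_{ji}$ divides the other.*
2. *If the Feigin–Odesskii conditions cut out $\mathcal S$, then the matrix is strongly symmetrizable.*

The class in part 1 strictly contains the three classes of §1.2. Part 2 is the converse of the result of [N3].

**Sources of the methods.** Localizing at a point to obtain a quiver is an idea from [N2]. The main new step is Theorem 2.1, whose only deep input is the intersection cohomology of fans. Lemma 2.2 is a standard kind of linearity argument, related to the Koszul duality of Braden and Lunts (see [Br, §4]). The statement about $\mathrm{Con}(G)$ below is a non-simplicial relative of the partition of unity for affine stresses [NZ]. Section 5 adapts the specialization filtration of [FHHSY], the ordered products of [Re], and the passage to subprogressions in [N3].

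## 2. A theorem on digraphs

Let $G=(V,E)$ be strong and put $P=\mathbb K[y_e]$. Let $\Theta$ be the kernel of $P\to\mathbb K[x_v]$, $y_{v\to w}\mapsto x_v-x_w$. It is generated by the linear forms $\sum c_ey_e$ with $c$ a circulation. Put $\bar P=P/\Theta$.

For $A\subset E$, put $M_A=M_{G\setminus A}P$. Let $J_A$ and $K_A$ be the image and kernel of
$$M_A/\Theta M_A\longrightarrow\bar P.$$
We omit the subscript when $A=\emptyset$. Since $y_eM_e\subset M\subset M_e$, we may define graded modules
$$\mathrm{Con}(G)=\Big(\bigcap_{e}J_e\Big)\Big/J,\qquad \mathrm{Rel}(G)=K\Big/\sum_ey_eK_e .$$
They measure the conditions and relations that do not come from proper subgraphs.

**Theorem 2.1.** *If $b(G)$ is even, both modules vanish. If $b(G)=2k+1$, both have dimension $g(G)$. In that case $\mathrm{Con}(G)$ is concentrated in degree $k$ and $\mathrm{Rel}(G)$ in degree $k+1$.*

Everything is defined over $\mathbb Q$, so in the proof we may take $\mathbb K=\mathbb R$.

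### 2.1. Pure sheaves

We use the theory of [BBFK, BL, Ka], surveyed in [Br, §2]. Let $\sigma$ be a pointed cone with zero face $o$. For a face $\tau$, let $\mathcal A_\tau$ be the ring of polynomial functions on its span, with linear forms in degree $1$.

A *sheaf* $\mathcal F$ consists of graded $\mathcal A_\tau$-modules $\mathcal F(\tau)$ with compatible restriction maps to smaller faces. All modules are bounded below and finite-dimensional in each degree. Put
$$\mathcal F(\partial\tau)=\varprojlim_{\eta<\tau}\mathcal F(\eta),\qquad \mathcal F(\tau,\partial\tau)=\ker\big(\mathcal F(\tau)\to\mathcal F(\partial\tau)\big).$$
A bar denotes $-\otimes_{\mathcal A_\tau}\mathbb R$. The sheaf is *pure* if each $\mathcal F(\tau)$ is free and surjects onto $\mathcal F(\partial\tau)$.

The pure sheaf $\mathcal L^\eta$ vanishes on faces not containing $\eta$ and has $\mathcal L^\eta(\eta)=\mathcal A_\eta$. For $\tau>\eta$, the module $\mathcal L^\eta(\tau)$ is the minimal free cover of $\mathcal L^\eta(\partial\tau)$. We quote two facts from the references above.

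* **(IH1)** For $\eta<\tau$, the module $\mathcal L^\eta(\tau)$ is generated in degrees $<\frac12(\dim\tau-\dim\eta)$. The module $\mathcal L^\eta(\tau,\partial\tau)$ is free and generated in degrees $>\frac12(\dim\tau-\dim\eta)$.
* **(IH2)** The Hilbert series of $\overline{\mathcal L^o(\tau)}$ and $\overline{\mathcal L^o(\tau,\partial\tau)}$ are $g_\tau(t)$ and $t^{\dim\tau}g_\tau(1/t)$.

Define an additive functor
$$W_\tau\mathcal F=\ker\big(\overline{\mathcal F(\tau)}\to\overline{\mathcal F(\partial\tau)}\big)=\mathrm{im}\big(\overline{\mathcal F(\tau,\partial\tau)}\to\overline{\mathcal F(\tau)}\big).$$
Every pure sheaf is isomorphic to $\bigoplus_\eta\mathcal L^\eta\otimes W_\eta\mathcal F$. The usual proof also works in infinite rank. One extends the isomorphism one face at a time, using that a free cover is the sum of a minimal free cover and a free module mapping to zero.

Every bounded complex $\mathcal F^\bullet$ of pure sheaves is homotopy equivalent to a *minimal* one, meaning that every $W_\tau$ kills the differential. Indeed, let $U$ be a complement to the kernel of $W_\tau(d^i)$. The corresponding component $\mathcal L^\tau\otimes U\to\mathcal L^\tau\otimes d(U)$ is an isomorphism, by Nakayama's lemma and induction on faces. Cancel it by Gaussian elimination, and do this once for each of the finitely many pairs $(\tau,i)$. The minimal complex has terms
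$$\mathcal F^i_{\min}=\bigoplus_\tau\mathcal L^\tau\otimes W^i_\tau,\qquad W^i_\tau=H^i(W_\tau\mathcal F^\bullet).$$

An element in cohomological position $i$ and polynomial degree $j$ has *weight* $i+2j$. Differentials raise weight by $1$.

**Lemma 2.2.** *Suppose that, for each $\tau$, the cohomology of $\overline{\mathcal F^\bullet(\tau)}$ has weights $\le\dim\tau$ and that of $\overline{\mathcal F^\bullet(\tau,\partial\tau)}$ has weights $\ge\dim\tau$. Then each $W^\bullet_\tau$ is concentrated in weight $\dim\tau$.*

*Proof.* Assume the complex is minimal, and induct on $\dim\tau$. By induction and (IH1), the summands indexed by $\eta<\tau$ contribute only weights $<\dim\tau$ to $\overline{\mathcal F^\bullet(\tau)}$. So in weights $\ge\dim\tau$ this complex agrees with $W_\tau^\bullet$, with zero differential. Any part of $W^\bullet_\tau$ of weight $>\dim\tau$ therefore survives in cohomology, and must vanish.

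Likewise, $\overline{\mathcal F^\bullet(\tau,\partial\tau)}$ agrees with $W_\tau^\bullet$ in weights $\le\dim\tau$. Hence the part of $W^\bullet_\tau$ of weight $<\dim\tau$ vanishes. ∎

### 2.2. Proof of Theorem 2.1

Put $\sigma=\sigma_G$ and $b=b(G)$. The cone $\sigma$ is generated by the coordinate functionals $\varepsilon_e\in Z^*$. Since $G$ has a strictly positive circulation, these are nonzero and $\sigma$ is pointed of dimension $b$.

For a face $\tau$, put $E_\tau=\{e:\varepsilon_e\in\tau\}$. This set is empty only for $\tau=o$. The sets $E_\tau$ are the complements of the supports of nonnegative circulations. Hence a set of edges is a feedback set exactly when it lies in no $E_\tau$ with $\tau\ne\sigma$.

**Step 1: two complexes.** For $A\subset E$, define
$$\mathcal K_A(\tau)=\begin{cases}\mathbb R[y_e:e\in E_\tau]&\text{if }A\subset E_\tau,\\0&\text{otherwise.}\end{cases}$$
Restrictions set variables to zero. A circulation $c$, viewed as a linear form on $\tau$, acts by $\sum_{e\in E_\tau}c_ey_e$. These modules are free over $\mathcal A_\tau$, because the $\varepsilon_e$ with $e\in E_\tau$ generate $\tau$.

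As a sheaf of vector spaces, $\mathcal K_A$ is a direct sum over monomials $y^m$. The summand of $y^m$ is $\mathbb R$ on the faces containing $\tau(A,m)$, and zero elsewhere, where $\tau(A,m)$ is the smallest face with $A\cup\operatorname{supp}m\subset E_\tau$. It follows that $\mathcal K_A$ is pure, and that $\mathcal K_A(\tau,\partial\tau)$ is spanned by the monomials with $\tau(A,m)=\tau$. In particular,
$$\mathcal K_A(\sigma)=P,\qquad\mathcal K_A(\sigma,\partial\sigma)=M_A,\qquad\overline{\mathcal K_A(\partial\sigma)}=\bar P/J_A.\tag{3}$$

With the usual signs, form the complexes
$$\mathcal C^i=\bigoplus_{|A|=i}\mathcal K_A,\qquad\qquad \mathcal B^{-i}=\bigoplus_{|A|=i}y^A\mathcal K_\emptyset .$$
The first uses the projections $\mathcal K_A\to\mathcal K_{A\cup e}$, and the second uses the inclusions. Note that $y^A\mathcal K_\emptyset$ is $\mathcal K_A$ with degrees raised by $|A|$.

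**Step 2: both satisfy Lemma 2.2.** At $o$, both complexes are $\mathbb R$ in position $0$ and degree $0$. Let $d=\dim\tau>0$. A bounded exact complex of free modules stays exact after applying the bar. There are four computations.

(a) $\mathcal C^\bullet(\tau)$ is a polynomial ring tensored with the augmented cochain complex of the simplex on $E_\tau$. It is exact.

(b) $\mathcal B^\bullet(\tau,\partial\tau)$ is a sum, over certain monomials $y^m\ne1$, of augmented chain complexes of the simplices on $\operatorname{supp}m$. It is exact.

(c) $\mathcal B^\bullet(\tau)$ is the Koszul resolution of $\mathbb R$. Its reduction has cohomology $\operatorname{Tor}_j^{\mathcal A_\tau}(\mathbb R,\mathbb R)$ in position $-j$ and degree $j$, for $0\le j\le d$. The weights are $j\le d$.

(d) In $\mathcal C^\bullet(\tau,\partial\tau)$, the summand of a monomial $y^m\ne1$ is contractible, by adding or removing from $A$ a fixed edge of $\operatorname{supp}m$. The summand of $1$ is the cochain complex of the simplex on $E_\tau$ relative to
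$$\Sigma=\{A:A\subset E_\eta\text{ for some }\eta<\tau\}.$$
Cover $\Sigma$ by the simplices on $E_\eta$, with $\eta$ a facet of $\tau$. This cover has the same nerve as the cover by facets of the boundary of a cross-section of $\tau$. Hence $\Sigma\simeq S^{d-2}$; for $d=1$ this means $\Sigma=\{\emptyset\}$. So the only cohomology is $\mathbb R$, in position $|A|=d$ and degree $0$. The reduction then has cohomology only in position $d-j$ and degree $j$, for $0\le j\le d$. The weights are $d+j\ge d$.

Thus Lemma 2.2 applies to both complexes.

For $\tau\ne o$, the complex $W_\tau\mathcal C^\bullet$ is a subcomplex of an exact complex starting in position $0$, by (a). Similarly, $W_\tau\mathcal B^\bullet$ is a quotient of an exact complex ending in position $0$, by (b). Both therefore have $H^0=0$, and so
$$\mathcal C^0_{\min}=\mathcal B^0_{\min}=\mathcal L^o .$$

**Step 3: conditions.** By (3), $\mathrm{Con}(G)=H^0\big(\overline{\mathcal C^\bullet(\partial\sigma)}\big)$. In the short exact sequence
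$$0\to W_\sigma\mathcal C^\bullet\to\overline{\mathcal C^\bullet(\sigma)}\to\overline{\mathcal C^\bullet(\partial\sigma)}\to0,$$
the middle complex is exact by (a). So $\mathrm{Con}(G)\cong H^1(W_\sigma\mathcal C^\bullet)$. By Lemma 2.2, this can be nonzero only in a degree $k$ with $1+2k=b$.

By Lemma 2.2 and (IH1), $\overline{\mathcal C^1_{\min}(\partial\sigma)}$ has weights $<b$, so it vanishes in degree $k$. Hence
$$\mathrm{Con}(G)\cong\overline{\mathcal L^o(\partial\sigma)}_k=\overline{\mathcal L^o(\sigma)}_k,$$
which has dimension $g(G)$ by (IH2).

**Step 4: relations.** Put $\kappa\mathcal F=\ker\big(\overline{\mathcal F(\sigma,\partial\sigma)}\to\overline{\mathcal F(\sigma)}\big)$. By (3), $\mathrm{Rel}(G)=H^0(\kappa\mathcal B^\bullet)$. In the short exact sequence
$$0\to\kappa\mathcal B^\bullet\to\overline{\mathcal B^\bullet(\sigma,\partial\sigma)}\to W_\sigma\mathcal B^\bullet\to0,$$
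the middle complex is exact by (b). So $\mathrm{Rel}(G)\cong H^{-1}(W_\sigma\mathcal B^\bullet)$. This can be nonzero only in a degree $j$ with $2j-1=b$, that is, for $b=2k+1$ and $j=k+1$.

By Lemma 2.2 and (IH1), $\kappa\mathcal B^{-1}_{\min}$ has weights $>b$, so it vanishes in degree $k+1$. Hence $\mathrm{Rel}(G)\cong\overline{\mathcal L^o(\sigma,\partial\sigma)}_{k+1}$, which has dimension $g(G)$ by (IH2). ∎

### 2.3. Arbitrary digraphs

Let $G$ be essential of order $k$. Under the pairing $(D,f)\mapsto D(\partial_x)f$, the space $\mathcal D_G$ is the annihilator of $(J\,\mathbb K[x])_k$. By Theorem 2.1 we can choose

* $D_{G,1},\dots,D_{G,g(G)}\in\mathcal D_G$ restricting to a basis of $\mathrm{Con}(G)^*$;
* $F_{G,1},\dots,F_{G,g(G)}\in\mathcal F_G$ projecting to a basis of $\mathrm{Rel}(G)$.

These are the elements meant in Theorem A.

For any digraph $\Gamma$, consider the multiplication map
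$$\mu_\Gamma:\mathbb K[x]\otimes_{\mathbb K[y]}M_\Gamma\to\mathbb K[x].$$
Say that $A\subset E(\Gamma)\setminus E(G)$ *isolates* a strong subgraph $G$ if every directed cycle of $\Gamma\setminus A$ lies in $G$. In that case $y^AM_G\subset M_\Gamma$.

**Corollary 2.3.** *Let $G$ range over the essential subgraphs of $\Gamma$.*

1. *If $f\in\operatorname{im}\mu_\Gamma$ and $D\in\mathcal D_G$, then $D(\partial_x)f$ vanishes wherever $x$ is constant on $V(G)$. Conversely, these conditions for all the $D_{G,r}$ imply $f\in\operatorname{im}\mu_\Gamma$.*
2. *The module $\ker\mu_\Gamma$ is generated by the elements $1\otimes y^AF_{G,r}$, where $A$ isolates $G$.*

*Proof.* Every feedback set of $\Gamma$ contains one of $G$. So $\operatorname{im}\mu_\Gamma$ lies in the ideal generated by $\operatorname{im}\mu_G$. The generators of this ideal are homogeneous polynomials in differences of the variables of $G$. Expand $f\in\operatorname{im}\mu_\Gamma$ in these variables at a point where they are all equal. Its Taylor term of degree $k$ lies in $\operatorname{im}\mu_G$, so $D$ kills it. This proves the first assertion.

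For the rest, induct on $|V(\Gamma)|+|E(\Gamma)|$. The case of one vertex is trivial.

Suppose $\Gamma$ has several strongly connected components $\Gamma_i$. Then $\mu_\Gamma=\bigotimes_i\mu_{\Gamma_i}$ over $\mathbb K$. Its image is the intersection of the ideals generated by the individual images. Its kernel is generated by tensors that have a kernel element in one factor and feedback monomials in the others. Both claims follow by induction.

Suppose $\Gamma$ is strong. Then $\mathbb K[x]=\bar P[x_0]$, where $x_0$ is the variable of any one vertex. Claim 2 follows from Theorem 2.1 and the induction hypothesis for the graphs $\Gamma\setminus e$.

For claim 1, induction gives $f=\sum_n f_nx_0^n$ with $f_n\in\bigcap_eJ_e$. If $\Gamma$ is not essential, then $f_n\in J$ by Theorem 2.1. If $\Gamma$ is essential of order $k$, we may subtract an element of the image and assume that each $f_n$ is homogeneous of degree $k$. The conditions for $G=\Gamma$ then read
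$$\sum_n\big(D_{\Gamma,r}(\partial_x)f_n\big)x_0^n=0 .$$
So every $f_n$ is zero in $\mathrm{Con}(\Gamma)$. ∎

The ideal and the conditions in part 1 are homogeneous, so part 1 also holds for formal power series.

## 3. Proof of Theorem A

### 3.1. A formula for lifts

Let $G=(V,E)$ be essential of order $k$. Let $X$ be the list of vectors in $\mathbb Z^E$ consisting of each unit vector $k+3$ times and the indicator vector of each directed cycle once. Let $\phi$ be its box spline [BHR], that is, the density of $\sum_{\gamma\in X}u_\gamma\gamma$ for independent uniform $u_\gamma\in[0,1]$.

The function $\phi$ has compact support in $\mathbb R_{\ge0}^E$ and is piecewise polynomial with rational coefficients. The repeated unit vectors make it of class $C^{k+1}$.

**Lemma 3.1.** *For $F\in\mathcal F_G$, a lift is given by the finite sum*
$$\widetilde F=\sum_{m\in\mathbb N^E}\big(F(\partial)\phi\big)(m)\prod_e(1-Y_e)^{m_e}.$$

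*Proof.* By linearity we may assume that $F$ has rational coefficients. The Laplace transform of $F(\partial)\phi$ is $F\beta$, where
$$\beta(y)=\prod_{\gamma\in X}\frac{1-\exp(-\gamma\cdot y)}{\gamma\cdot y}.$$
For purely imaginary $y$, Poisson summation gives
$$\widetilde F(1-\exp(-y))=\sum_{n\in\mathbb Z^E}(F\beta)(y+2\pi\mathrm i\,n).$$
The terms are $O\big(\prod_e(1+|n_e|)^{-2}\big)$, so the sum converges absolutely.

Suppose $y_e=0$ along a directed cycle $C$. If $n_e\ne0$ for some $e\in C$, the factor $\beta$ vanishes. Otherwise the factor $F$ vanishes. By Zariski density, $\widetilde F\in(Y_e:e\in C)$. Thus $\widetilde F\in\mathsf M_G$.

Suppose $y_{v\to w}=x_v-x_w$. The factor $\beta$ vanishes unless $n$ is orthogonal to all directed cycles. These span $Z$, so in the remaining terms $y+2\pi\mathrm i\,n$ is again a vector of differences, and $F$ vanishes. Thus $\widetilde F$ vanishes under $Y_{v\to w}=1-u_w/u_v$.

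Finally, each term with $n\ne0$ has an uncancelled factor $(1-\exp(-y_e))^{k+3}$. So these terms sum to $O(|y|^{k+3})$ near $0$. Since $\beta(0)=1$, the lowest-order term is $F$. ∎

### 3.2. Reduction to commutative algebra

The statements commute with field extension, so assume that $\mathbb K$ is algebraically closed. Fix $N$ and put $\Gamma=\Gamma_N$.

For a total order $\prec$ on $N$, let $A_\prec$ be the set of edges $v\to w$ with $v\prec w$. It is a feedback set, and
$$\Delta\prod_{v\prec w}\zeta(z_v,z_w)=u_\prec\,\ell^{A_\prec}$$
for a unit $u_\prec\in\mathcal O$. Write $\mathsf e_\prec$ for the ordered product of the series $\mathsf e(z_v)$.

The admissible orders for $Y^m$ are the linear extensions of a partial order. So they are connected by adjacent transpositions. For two admissible orders differing by such a transposition, the two expressions (2) agree, by relation (1) multiplied by a Laurent polynomial. Thus $\Xi_N$ is well defined.

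Let $Y_e$ act on $\mathcal O$ by $\ell_e$, and put $\mathcal M=\mathcal O\otimes_{\mathbb K[Y]}\mathsf M_\Gamma$. Writing CT for the constant term, define
$$\pi:\mathcal M\to\widetilde U_{\mathbf n},\quad f\otimes\Phi\mapsto\mathrm{CT}\big(f\,\Xi_N(\Phi)\big),\qquad\qquad\mu:\mathcal M\to\mathcal O,\quad f\otimes\Phi\mapsto f\,\Phi(\ell).$$
The map $\pi$ is onto, since $\pi(fu_\prec\otimes Y^{A_\prec})=\mathrm{CT}(f\mathsf e_\prec)$. The definitions give
$$\pi\circ\rho=\operatorname{sgn}(\rho)\,\pi\quad(\rho\in\mathfrak S),\qquad\Upsilon\circ\pi=\Delta^{-1}\mathrm{Alt}\circ\mu .$$
The map $\mu$ is $\mathfrak S$-equivariant and $|\mathfrak S|$ is invertible. Antisymmetrizing therefore gives
$$\mathcal S_{\mathbf n}=\{R\in\mathcal V_{\mathbf n}:\Delta R\in\mathcal J_\Gamma\},\qquad(\ker\Upsilon)_{\mathbf n}=\pi(\ker\mu).\tag{4}$$
Here $\mathcal J_\Gamma=\operatorname{im}\mu$ is the ideal generated by the $\ell^A$ with $A$ a feedback set of $\Gamma$.

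### 3.3. Localization

For $p\in(\mathbb K^\times)^N$, let $\Gamma_p$ be the spanning subgraph of edges with $\ell_e(p)=0$. Its essential subgraphs are exactly the wheels $G$ with $p\in T_G$.

Put $z_v=p_v\exp(x_v)$. The completion of $\mathcal O$ at $p$ is then $\mathbb K[[x]]$, and $z_v\partial_{z_v}=\partial_{x_v}$. The map $\mathbb K[Y]\to\mathbb K[[x]]$ factors through
$$P'=\mathbb K[[y_e:e\in\Gamma_p]]\,[Y_e^{\pm1}:e\notin\Gamma_p],\qquad Y_e=1-\exp(-y_e)\ \text{ for }e\in\Gamma_p.$$
This ring is flat over both $\mathbb K[Y]$ and $\mathbb K[y]$, and $\mathsf M_\Gamma P'=M_{\Gamma_p}P'$. Consequently *the completion of $\mu$ at $p$ is the completion of the graded map $\mu_{\Gamma_p}$.*

**The image.** Membership in $\mathcal J_\Gamma$ can be tested in all completions, and so can vanishing on $T_G$. Hence (4) and Corollary 2.3(1) show that the conditions (W) cut out $\mathcal S_{\mathbf n}$, and that the $D_{G,r}$ suffice.

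**The kernel.** On a wheel $G$, rescaling the variables turns $\ell_{v\to w}$ into $1-u_w/u_v$. So $\widetilde F(\ell)=0$, and the relations (R) lie in $\ker\Upsilon$.

Conversely, consider the elements
$$1\otimes Y^A\widetilde F_{G,r}\in\ker\mu,\qquad G\text{ a wheel},\quad A\text{ isolating }G\text{ in }\Gamma.\tag{5}$$
If $A_0$ isolates $G$ in $\Gamma_p$, take $A=A_0\cup(E(\Gamma)\setminus E(\Gamma_p))$. The lowest-degree term of (5) at $p$ is then a nonzero multiple of $1\otimes y^{A_0}F_{G,r}$. By Corollary 2.3(2), the elements (5) generate every completion of $\ker\mu$. So they generate $\ker\mu$.

It remains to show that $\pi$ sends their $\mathcal O$-multiples into the ideal of relations. Since $A$ isolates $G$, we have $A\supset A_G$, and the strongly connected components of $\Gamma\setminus A$ are $G$ and single vertices. Order the components so that all edges of $\Gamma\setminus A$ between them point backward. For each monomial of $\widetilde F=\widetilde F_{G,r}$, refine this to an admissible order. Formula (2) gives
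$$\Xi_N(Y^A\widetilde F)=h\cdot\mathsf e(\cdot)\cdots\mathsf e(\cdot)\;\Xi_{V(G)}(Y^{A_G}\widetilde F)\;\mathsf e(\cdot)\cdots\mathsf e(\cdot)\tag{6}$$
for some $h\in\mathcal O$. All coefficients of this series lie in the two-sided ideal generated by (R). By (4), Theorem A follows. ∎

## 4. Proof of Theorem B

**The matrix.** Give each vertex $v$ of $G$ its own colour, with $d_{vv}=6$. For each edge $v\to w$, introduce six new colours forming a chain
$$v-\alpha_1-\beta_1-\alpha_2-\beta_2-\alpha_3-\beta_3-w .$$
Put $d_{\alpha_r\alpha_r}=6$ and $d_{\beta_r\beta_r}=4$. Put $d_{ij}=-6$ for consecutive colours in a chain, and let all other off-diagonal entries be $0$. The off-diagonal Cartan entries lie in $\{0,-2,-3\}$.

**The wheel.** Define a coloured set $N$ and a point $p$ with coordinates $q^h$, where along each chain the heights $h$ are as follows.

| colour | $v$ | $\alpha_1$ | $\beta_1$ | $\alpha_2$ | $\beta_2$ | $\alpha_3$ | $\beta_3$ | $w$ |
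|---|---|---|---|---|---|---|---|---|
| heights | $0$ | $-6,0$ | $-6,-2,2$ | $-4,2$ | $-4,0,4$ | $-2,4$ | $-2,2,6$ | $0$ |

An edge of $\Gamma_p$ within colour $i$ raises the height by $d_{ii}$. An edge between consecutive colours lowers it by $6$. By inspection, the only edges join successive heights in the table, from left to right. So $G'=\Gamma_p$ is a subdivision of $G$, and it is a wheel with $g(G')=g(G)$.

The stabilizer of $G'$ in $\mathfrak S$ is trivial. Moreover, no other wheel $H\subset\Gamma=\Gamma_N$ contains $G'$. Indeed, we would have $T_H=T_{G'}=\mathbb K^\times p$, and hence $H\subset\Gamma_p$.

**Part 1.** Put $\mathcal J'=\bigcap_{e\in G'}\mathcal J_{\Gamma\setminus e}$. Every wheel other than $G'$ lies in one of these graphs $\Gamma\setminus e$. So each $f\in\mathcal J'$, used in place of $\Delta R$, satisfies the conditions of every wheel except possibly $G'$.

By flatness, the completion of $\mathcal J'$ at $p$ is generated by the ideal $\bigcap_eJ_e$ of $G'$. So any $\nu\in(\bigcap_eJ_e)_k$ is the degree-$k$ Taylor term of some $f\in\mathcal J'$. Put $R=\mathrm{Alt}(f)/\Delta$. It satisfies the conditions of all wheels not conjugate to $G'$. For $\rho\ne1$, the function $\rho f$ satisfies the conditions of $G'$. Hence
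$$D_{G',r}(z\partial_z)(\Delta R)(p)=D_{G',r}(\partial_x)\nu .$$
These $g(G)$ numbers can be prescribed arbitrarily.

**Part 2.** Define $\psi:\widetilde U_{\mathbf n}\to\mathcal M$ by
$$\mathrm{CT}(f\mathsf e_\prec)\mapsto\mathrm{Alt}(fu_\prec\otimes Y^{A_\prec}).$$
This is well defined on words. It also respects (1). Indeed, if $\prec,\prec'$ are the two orders involved, then before antisymmetrization both sides give multiples of $1\otimes Y^{A_\prec\cup A_{\prec'}}$ with the same image under $\mu$. By construction $\psi\pi=\mathrm{Alt}$.

Consider the ideal generated by the relations of wheels not conjugate to $G'$. In degree $\mathbf n$ it is spanned by elements $\pi(f\otimes Y^A\widetilde F)$, where $A$ isolates such a wheel $H$ and $F\in\mathcal F_H$. To see this, use (6) with $A$ consisting of $A_H$ and the forward edges not inside $V(H)$; then $h$ is a unit.

If $A$ isolates a wheel $H\ne G'$, then $A$ contains an edge $e$ of $G'$, since otherwise $G'\subset H$. So at $p$, the element $f\otimes Y^A\widetilde F$ lies in the completion of $y_eK_e$. Hence $\psi$ sends the ideal to zero in $\mathrm{Rel}(G')\otimes_{\bar P}\mathbb K[[x]]$.

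The same argument kills the terms with $\rho\ne1$ in $\psi\pi(1\otimes Y^{A_{G'}}\widetilde F_{G',1})$. The remaining term begins with a nonzero multiple of $F_{G',1}$, so it is nonzero in that module. This relation is therefore not in the ideal. ∎

## 5. Proof of Theorem C

Again assume that $\mathbb K$ is algebraically closed. For a point $p$, write $p_v=c_vq^{h_v}$, with $c_v$ in a fixed set of representatives of $\mathbb K^\times/q^{\mathbb Z}$. Call $h_v$ the *height* of $v$.

A *string* is a one-colour directed path in $\Gamma_p$, possibly a single vertex. Its *midpoint* is its mean height. For strings of different colours, $n(s,t)$ is the number of edges from $s$ to $t$, in agreement with §1.4.

### 5.1. Two strings

**Lemma 5.1.** *Let $s,t$ be strings of colours $i\ne j$.*

1. *There are $m(s,t)$ directed cycles in $s\cup t$, each crossing once in each direction, whose crossing edges are all distinct.*
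2. *If one of $d_{ii},d_{jj}$ divides the other and $\operatorname{mid}s\le\operatorname{mid}t$, then $n(s,t)=m(s,t)$.*

*Proof.* We may assume that some edge joins the two strings. Identify them with their sets of heights. Put $\delta=-d_{ij}$ and $L=\operatorname{lcm}(d_{ii},d_{jj})$, so that $L\mid2\delta$.

The ends in $s$ of crossing edges lie in one class $c$ modulo $L$, and the ends in $t$ lie in the class $c+\delta$. Let $\bar s\subset s$ and $\bar t\subset t$ be the parts in these classes, with extremes $s_\pm$ and $t_\pm$. The tails of edges $s\to t$ form the set $S=\bar s\cap(\bar t+\delta)$. The heads of edges $t\to s$ form the set $S'=\bar s\cap(\bar t-\delta)$.

Suppose $\operatorname{mid}\bar s\le\operatorname{mid}\bar t$, that is, $s_+-t_-\le t_+-s_-$. The intervals defining $S$ and $S'$ have lengths
$$\min\big(s_+-s_-,\ \ t_+-t_-,\ \ s_+-t_-\mp\delta,\ \ t_+-s_-\pm\delta\big),$$
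with the upper signs for $S$. So the first length is at most the second. Their left ends differ by
$$r=\max(s_-,t_-+\delta)-\max(s_-,t_--\delta)\in[0,2\delta]\cap L\mathbb Z .$$
Hence $S-r\subset S'$. For each $h\in S$ we obtain a cycle: go up $s$ from $h-r$ to $h$, cross, go up $t$ from $h-\delta$ to $h-r+\delta$, and cross back. This gives $n(s,t)\le n(t,s)$ and, by symmetry, part 1.

In part 2, one of the strings equals its barred version, and the other is trimmed by less than $L$ at each end. So $\operatorname{mid}\bar t-\operatorname{mid}\bar s>-L/2$. This difference lies in $\frac L2\mathbb Z$, so it is nonnegative. ∎

By part 1, every feedback set contains an edge of $s$, an edge of $t$, or at least $m(s,t)$ crossing edges. After the two-string specialization, $\Delta$ is not divisible by $u-u'$. So by (4), *the two-string conditions hold on $\mathcal S$ for every symmetrizable matrix.*

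### 5.2. Sufficiency

Assume the divisibility hypothesis. It says that one of $d_{ii},d_{jj}$ divides the other whenever $d_{ij}<0$.

Fix $p$, with stabilizer $\mathfrak S_p$. Let $\Delta_p=\prod(x_v-x_w)$, taken over unordered pairs with the same colour and coordinate. Define two spaces of $\mathfrak S_p$-invariant polynomials $f(x)$.

* $f\in\Lambda$ if, for any strings $s,t$ of different colours, setting the variables on them equal to $x_s$ and $x_t$ makes $f$ divisible by $(x_s-x_t)^{m(s,t)}$.
* $f\in\Lambda_0$ if $\Delta_pf\in\operatorname{im}\mu_{\Gamma_p}$.

As above, $\Lambda_0\subset\Lambda$. If $R$ satisfies the two-string conditions, its Taylor terms at $p$ lie in $\Lambda$. By (4) and §3.3, it suffices to prove $\Lambda=\Lambda_0$.

The *type* of a string is its colour together with its set of coordinates. Order the types so that midpoints weakly increase. For partitions $\lambda,\nu$ of $N$ into strings, write $\nu>\lambda$ if $\nu$ has fewer strings of the first type whose multiplicities differ. Write $\nu\sim\lambda$ if no multiplicities differ; this means $\nu\in\mathfrak S_p\lambda$. Let $X_\lambda$ be the subspace on which $x$ is constant on each string of $\lambda$.

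Take $0\ne f\in\Lambda$, and choose $\lambda$ maximal with $f|_{X_\lambda}\ne0$. A *block* is the union of all strings of $\lambda$ of one type. Let $A$ be the set of edges from earlier blocks to later ones. It is a feedback set, since edges inside a block raise the height. Let $\Delta'$ be the product of the factors of $\Delta_p$ that involve two different blocks. Put
$$\Pi=\frac1{\Delta'}\prod_{(v\to w)\in A}(x_v-x_w).$$
This is invariant under the subgroup $\mathfrak H\subset\mathfrak S_p$ preserving every block. Its denominator does not vanish identically on any $X_\nu$.

**Claim 1.** *On $X_\lambda$, the function $\Pi$ is a nonzero polynomial that divides $f$.*

On $X_\lambda$, $\Pi$ is a product of powers of the forms $x_s-x_t$, with $s$ of earlier type than $t$.

If the colours differ, the exponent is $n(s,t)$. This equals $m(s,t)$ by Lemma 5.1(2), so the power divides $f$.

If the colours agree, the exponent is $0$ unless the representatives $c_v$ agree too. In that case it equals
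$$[\max s+d_{ii}\in t]-[\min s\in t],$$
where brackets denote truth values. Since $\operatorname{mid}s\le\operatorname{mid}t$ and the types differ, $\min s\in t$ forces $\max s+d_{ii}\in t$. So the exponent is $0$ or $1$.

Suppose it is $1$. Detach the part of $t$ above $\max s$ and append it to $s$. This gives a new partition $\nu$. The lengthened string, the remainder of $t$ (if nonempty), and $t$ itself all have larger midpoint than $s$. So $\nu>\lambda$. The hyperplane $x_s=x_t$ of $X_\lambda$ lies in $X_\nu$, so $f$ vanishes on it. This proves Claim 1.

**Claim 2.** *If $\nu\gtrsim\lambda$ and $\Pi|_{X_\nu}\ne0$, then $\nu\in\mathfrak H\lambda$.*

No edge of a string of $\nu$ lies in $A$. Consider a string of $\nu$ through a lowest vertex of the first block. Going upward, it cannot leave that block. So its top and bottom are no higher than those of the block. If either were strictly lower, its type would precede all types of $\lambda$, giving $\nu<\lambda$. Hence these strings fill the first block. Delete that block and repeat. This proves Claim 2.

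By Claim 1, $f=\varphi\Pi$ on $X_\lambda$, where $\varphi$ is a polynomial symmetric in strings of equal type. Extend $\varphi$ to an $\mathfrak H$-invariant polynomial by replacing $x_s$ with the variable of the lowest vertex of $s$. Put
$$f'=\frac1{|\mathfrak H|}\sum_{\rho\in\mathfrak S_p}\rho(\varphi\Pi).$$
Then $\Delta_pf'$ is an antisymmetric element of $\operatorname{im}\mu_{\Gamma_p}$. So $f'$ is a polynomial and lies in $\Lambda_0$.

By Claim 2, $f'$ vanishes on $X_\nu$ for $\nu>\lambda$. On $X_\lambda$ only the terms with $\rho\in\mathfrak H$ survive, so $f'=f$ there. Thus $f-f'$ vanishes on all $X_\nu$ with $\nu\gtrsim\lambda$. There are finitely many partitions, and the partition into single vertices gives the whole space. Repeating the construction therefore shows $f\in\Lambda_0$.

### 5.3. Necessity of the hypotheses

Suppose that $\Delta(p)\ne0$ and that $\Gamma_p$ contains a directed cycle. By (4), all of $\mathcal S_{\mathbf n}$ vanishes at $p$.

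Suppose also that $\Gamma_p$ contains no cycle made of two strings. By Lemma 5.1(1), $p$ then avoids all loci on which the two-string conditions impose vanishing. Their union is closed and $\mathfrak S$-stable, so some symmetric Laurent polynomial vanishes on it but not at $p$. A high power of this polynomial satisfies the two-string conditions and does not lie in $\mathcal S$. The same argument applies to the Feigin–Odesskii conditions if $\Gamma_p$ contains none of their cycles.

For $d_{ij}<0$, write $d_{ii}=ad$, $d_{jj}=bd$ and $-2d_{ij}=rabd$, with $\gcd(a,b)=1$ and $r\ge1$. A cycle made of an $i$-string with $\alpha$ edges and a $j$-string with $\beta$ edges satisfies
$$\alpha a+\beta b=rab .$$
Hence $\alpha\ge b$ or $\beta=ra$. The Feigin–Odesskii cycles are $(\alpha,\beta)=(rb,0)$ and $(0,ra)$.

Suppose divisibility fails, so that $a,b\ge2$. Join four strings of colours $i,j,i,j$, having
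$$1,\qquad ra-1,\qquad b-1,\qquad(r-1)a+1$$
edges respectively. Their total rise is $2rabd=-4d_{ij}$, so they close up into a directed cycle. The heights of the two $i$-strings differ by $-bd\not\equiv0\pmod{ad}$. Those of the two $j$-strings differ by $-ad\not\equiv0\pmod{bd}$. Thus the resulting point has $\Delta(p)\ne0$, and these four are its maximal strings. Every $i$-string has fewer than $b$ edges and every $j$-string has fewer than $ra$ edges. So there is no two-string cycle. This completes part 1, and proves part 2 when $a,b\ge2$.

Suppose $r\ge2$. The two-string cycle with $(\alpha,\beta)=(b,(r-1)a)$ gives a point whose graph contains no Feigin–Odesskii cycle. Hence those conditions can suffice only if $r=1$ and $\min(a,b)=1$ for all adjacent $i,j$. This is exactly strong symmetrizability. ∎
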